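\documentclass[12pt, a4paper]{article}
\usepackage{titlesec}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Hw}{H^2_\omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\titleformat{\section}{\normalfont\scshape\centering}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.5em}{}

\begin{document}
\title{\textbf{On weighted shifts of subexponential growth and their invariant subspaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
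\maketitle

\begin{abstract}
\noindent
We describe the shift invariant subspaces of the Hilbert spaces of power series with $\sum |a_n|^2e^{2\omega(n)}<\infty$, for a class of concave weights $\omega$ which includes $cn^\beta$ for all $c>0$ and $0<\beta<1$. Each such subspace is determined by an inner function and by orders of vanishing on the unit circle, and it has a single generator. Dually, each proper backward shift invariant subspace of the corresponding large Bergman space is spanned by a model space and by rational functions with poles on the circle. The result depends on the exact norm: it can fail if the weights $e^{\omega(n)}$ are multiplied by an oscillating factor between $n^{-1/2}$ and $2$. The proof combines a maximum principle across the circle with an approximate identity consisting of outer functions.
\end{abstract}

\section{Introduction and main results}

There are few operators whose invariant subspaces can be listed completely, and the unilateral shift is the best known of them. Once the shift is given a weight, the list is usually lost. If the norms of the monomials tend to zero, as in the Bergman spaces, there is little hope for a full description. If they grow quickly, the underlying space consists of functions which are smooth up to the boundary, and one expects an invariant subspace to be determined by the common zeros and the common inner factor of its elements. We will prove this for weights such as $\exp(cn^\beta)$, and show how much the conclusion depends on the precise norm.

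Let $\D$ be the unit disk and $\T$ the unit circle. We use freely the factorization theory of the Hardy spaces and of the Smirnov class $N^+$, as presented in \cite{garnett}. Call a real function $\omega$ on $[0,\infty)$ \emph{admissible} if for large $t$ it is of class $C^2$ with $\omega'(t)>0$, and
\begin{equation}\label{adm}
0<\liminf_{t\to\infty}\frac{-t\omega''(t)}{\omega'(t)}\le\limsup_{t\to\infty}\frac{-t\omega''(t)}{\omega'(t)}<1 .
\end{equation}
Examples are the functions which for large $t$ equal $ct^\beta(\log t)^{a}+b\log t$, where $c>0$, $0<\beta<1$ and $a,b\in\R$. Our object of study is the Hilbert space
\[
\Hw=\Big\{f(z)=\sum_{n\ge0}a_nz^n:\ \|f\|^2=\sum_{n\ge0}|a_n|^2e^{2\omega(n)}<\infty\Big\}.
\]
An \emph{invariant subspace} is a closed subspace $M$ with $zM\subset M$. Functions in $\Hw$ are infinitely differentiable in $\cD$, so each has an order of vanishing $\ord_\zeta f\in\{0,1,\dots,\infty\}$ at every $\zeta\in\T$. We say that $f$ is \emph{flat} on a set if this order is infinite at all of its points. For an invariant subspace $M\ne\{0\}$, let $\Theta_M$ be the greatest common inner divisor of its elements, and put $\kappa_M(\zeta)=\min_{f\in M}\ord_\zeta f$. The subspace is called \emph{standard} if
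\begin{equation}\label{standard}
M=\{g\in\Hw:\ g\in\Theta_MH^\infty \text{ and } \ord_\zeta g\ge\kappa_M(\zeta)\text{ for all }\zeta\in\T\}.
\end{equation}

Descriptions of this type go back to the theorem of Beurling and Rudin on ideals in the disk algebra \cite{rudin}. Taylor and Williams \cite{tw} obtained one for the algebra $\mathcal A^\infty$ of analytic functions smooth in $\cD$. Korenblum \cite{kor72} treated the Hilbert space of functions with derivative in $H^2$, and his result has been extended to many other spaces of finite smoothness (see \cite{shirokov} and \cite{bouya}). For absolutely convergent Taylor series, on the other hand, even a corrected form of the description is false \cite{esz}. The problem for general weighted shifts is a main theme of the monograph of Nikolski \cite{nikolski} and of the survey of Shields \cite{shields}.

Among faster weights, the case $\sum\omega(n)n^{-3/2}=\infty$ is classical. No non-zero function is then flat at any point \cite{kor65}, and the resolvent method of Carleman and Domar \cite{domar} applies directly. When the series converges, infinite Blaschke products, singular factors and perfect sets of flat points all occur. The sets of flat points were characterized for the Gevrey classes by Hru\v{s}\v{c}ev \cite{hruscev}, and subspaces with a small spectrum have been studied in various weighted algebras (see \cite{nikolski} and \cite{atzmon}). To our knowledge, the full lattice has not been described for any Hilbert space in this range. Our main result is the following.

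\begin{thm}\label{main}
If $\omega$ is admissible, then every non-zero invariant subspace of $\Hw$ is standard.
\end{thm}

In particular, two functions generate the same invariant subspace if and only if they have the same inner factor and the same orders of vanishing on $\T$. There are no other subspaces than these.

\begin{cor}\label{cyclic}
If $\omega$ is admissible, then every invariant subspace of $\Hw$ is generated by a single function.
\end{cor}

Under the Cauchy pairing, the dual of $\Hw$ is the space $H^2_{-\omega}$. By Laplace's method, the spaces so obtained include the Bergman spaces with weights $\exp(-c(1-|z|)^{-a})$, where $c>0$ and $0<a\le1$. The proper backward shift invariant subspaces of $H^2$ are the model spaces $K_\Theta=H^2\ominus\Theta H^2$, and their elements are recognized by their pseudocontinuations \cite{dss}. For Bergman spaces with standard weights see \cite{arr}. For large Bergman spaces we obtain a complete list.

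\begin{cor}\label{backward}
Let $\omega$ be admissible, and let $N$ be a proper closed subspace of $H^2_{-\omega}$ which is invariant under the backward shift. Then there are an inner function $\Theta$ and a function $\kappa:\T\to\{0,1,\dots,\infty\}$ such that $N$ is the closed linear span of $K_\Theta$ and the functions
\[
z^j(1-\overline\zeta z)^{-j-1},\qquad \zeta\in\T,\quad 0\le j<\kappa(\zeta).
\]
\end{cor}

Theorem \ref{main} is a statement about one fixed norm. In a class such as $\mathcal A^\infty$ or a Gevrey class, one may give up a power of $n$, or even a constant factor in the exponent, at each step of an argument. No loss of this kind is allowed here, and for a good reason: a perturbation of polynomial size can make the theorem false.

\begin{thm}\label{example}
Consider the admissible weight given by $\omega(t)=\pi t^{1/4}-\frac{15}{16}\log t$ for $t\ge1$. Put $v_0=1$ and
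\[
v_n=e^{\omega(n)}\big(|\sin(\pi n^{1/4})|+n^{-1/2}\big),\qquad n\ge1 .
\]
Then $v_{n+1}/v_n\to1$, and the space with norm $(\sum|a_n|^2v_n^2)^{1/2}$ has a non-zero invariant subspace which is not standard.
\end{thm}

The idea behind the proof of Theorem \ref{main} comes from the work of Limani and Malman \cite{lm} on smooth functions in model spaces. They remove the boundary singularities of a function in $K_\Theta$ by co-analytic Toeplitz operators whose symbols are outer functions $H_n$, flat on the singular set, and they truncate $\log|H_n|$ so that $H_n\to1$. For us the annihilator of $M$ takes the place of the model space. Given $\phi$ in the annihilator and $g$ in the right-hand side of \eqref{standard}, we apply to $\phi$ the Toeplitz operator associated with $g$. The resulting function $\Psi$ is analytic off the set $E$ on which $M$ is flat, and we must show that it vanishes. A maximum principle shows that $g$ has reduced the singularities of $\phi$ to polynomial size. What remains is removed by truncated outer functions $H_n$. To make $H_ng$ converge to $g$ in the exact norm, we construct them on a domain larger than the disk.

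Several other known ideas enter. We use the pseudoanalytic extensions of Dyn'kin \cite{dynkin}, together with Volberg's device of correcting such an extension where it is not too small \cite{volberg}. Both were applied to translation invariant subspaces by Borichev and Hedenmalm \cite{bh}. Proposition \ref{lower} below is closely related to Hru\v{s}\v{c}ev's necessary condition in \cite{hruscev}. The use of a maximal function with respect to a supersolution is taken from the work of Quinn and Verbitsky \cite{qv} on sublinear equations. The construction in Theorem \ref{example} is in the spirit of the examples in weighted polynomial approximation given by Koosis \cite{koosis} and Borichev \cite{borichev}.

Condition \eqref{adm} forces $\omega$ to grow at least like a small power of $t$. Our proof uses this, and it does not cover slower weights such as $(\log t)^2$. We do not know whether concavity alone suffices for weights which grow faster than $\log t$.

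Section \ref{prel} collects facts about the weight, the extensions and the function $\Psi$. The maximum principle is proved in Section \ref{maxsec}, and the approximate identity is constructed in Section \ref{apprsec}. The results stated above are deduced in Section \ref{proofs}.

\section{Preliminaries}\label{prel}

Throughout, $y=\log|z|$, and $dA$ is area measure divided by $\pi$. The letters $c$, $C$ and $k$ denote positive constants which may change from line to line. They may depend on $\omega$ and on the functions and sets under consideration, but not on points or radii.

\subsection{The conjugate weight.}
The space $\Hw$ is unchanged if we add a constant to $\omega$ or alter it on a bounded interval. We may therefore assume that $\omega(0)=0$ and that, for some $\alpha\in(0,1)$,
\[
\frac{\alpha}{1+\alpha}\le\frac{-t\omega''(t)}{\omega'(t)}\le\frac1{1+\alpha},\qquad t>0 .
\]
For $y>0$ define
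\[
\Lambda(y)=\sup_{t\ge0}\,(\omega(t)-ty),\qquad m(y)=-y\Lambda'(y).
\]
The supremum is attained at $t=(\omega')^{-1}(y)=-\Lambda'(y)$. It follows that $\alpha\le-ym'(y)/m(y)\le1/\alpha$ and that $\Lambda(y)=\int_y^\infty m(t)\,dt/t$. Integration gives $m\asymp\Lambda$ and
\begin{equation}\label{doubling}
s^\alpha\le\frac{\Lambda(y/s)}{\Lambda(y)}\le s^{1/\alpha},\qquad s\ge1,
\end{equation}
with the same bounds for $m$. It also gives
\begin{equation}\label{tangent}
m(y)\,\frac{s^{-\alpha}-1}{\alpha}\le\Lambda(sy)-\Lambda(y)\le m(y)\,\frac{s^{-1/\alpha}-1}{1/\alpha},\qquad s>0 .
\end{equation}
In particular $\Lambda(sy)\ge\Lambda(y)-m(y)\log s$.

In the proofs we realize the dual space $(\Hw)^*$ outside the disk. It consists of the functions $\phi(z)=\sum_{n\ge0}b_nz^{-n-1}$ with $\sum|b_n|^2e^{-2\omega(n)}<\infty$, and the pairing is $\ip f\phi=\sum a_nb_n$. Put
\[
\rho=m(y)^{1/2}y^{-1}e^{-2\Lambda(y)}\qquad\text{for }0<y<1,
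\]
and $\rho=0$ elsewhere. Integrals involving $1/\rho$ are taken over $0<y<1$.

\begin{prop}\label{moments}
The moments $\mu_n=\int|z|^{-2n-2}\rho\,dA$ satisfy $\mu_n\asymp e^{-2\omega(n)}$. Every $\phi\in(\Hw)^*$ satisfies $\int|\phi|^2\rho\,dA\asymp\|\phi\|^2$, and $|\phi|\le Cy^{-k}e^{\Lambda(y)}$ for $0<y<1$.
\end{prop}

\begin{proof}
Let $n$ be large and $y_n=\omega'(n)$. Then $m(y_n)=ny_n$ and $\omega(n)=\Lambda(y_n)+ny_n$, so
\[
\mu_ne^{2\omega(n)}=2\int_0^{1/y_n}m(sy_n)^{1/2}e^{-2[\Lambda(sy_n)-\Lambda(y_n)+m(y_n)(s-1)]}\,\frac{ds}s .
\]
By \eqref{tangent}, the bracket divided by $m(y_n)$ lies between the values for $a=\alpha$ and $a=1/\alpha$ of $(s^{-a}-1)/a+s-1$. This is a convex function of $s$ with a non-degenerate minimum $0$ at $s=1$. By \eqref{doubling} for $m$ and Laplace's method, the integral is bounded above and below. The norm equivalence follows by orthogonality.

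For the pointwise bound it suffices to estimate $\sum_ne^{2\omega(n)-2ny}$. Each term is at most $e^{2\Lambda(y)}$. Since $\omega(n)\le Cn^{1/(1+\alpha)}$, all but $Cy^{-k}$ of the terms are at most $e^{-ny}$.
\end{proof}

\subsection{Pseudoanalytic extensions.}
To $f=\sum a_nz^n\in\Hw$ we associate the functions
\[
D_f(z)=\rho(z)\sum_{n\ge0}\frac{a_n}{\mu_n}\,\overline z^{\,-n-1},\qquad F(\lambda)=\int\frac{D_f(z)}{z-\lambda}\,dA(z).
\]
The extension of a function called $g$ will be denoted by $G$.

\begin{prop}\label{ext}
Let $f\in\Hw$.
\begin{enumerate}[(i)]
\item We have $\int|D_f|^2\rho^{-1}dA<\infty$, and $|D_f|\le Cy^{-k}e^{-\Lambda(y)}$ for $y>0$.
\item $F$ is continuous, $\dbar F=-D_f$, $F=f$ in $\cD$, and $F=0$ for $|z|\ge e$. Moreover, $\ip{z^jf}\phi=\int z^jD_f\phi\,dA$ for $j\ge0$ and $\phi\in(\Hw)^*$.
\item If $\zeta\in\T$ and $\ord_\zeta f\ge j$, then $F=(z-\zeta)^jF_j$, where $F_j$ is continuous, $\dbar F_j=-(z-\zeta)^{-j}D_f$ is bounded, and $F_j(\zeta)=f^{(j)}(\zeta)/j!$.
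\item If $f$ is flat at $\zeta$, then $|F(z)|\le Ce^{-\Lambda(|z-\zeta|)/2}$, with $C$ independent of $\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $D_f$ is $\rho$ times the conjugate of an element of $(\Hw)^*$, so (i) follows from Proposition \ref{moments}. By orthogonality, $\int D_fz^{-n-1}dA=a_n$ and $\int D_fz^n\,dA=0$ for $n\ge0$. This gives (ii).

By (i) we may differentiate under the integral sign up to $\T$, and we get $f^{(l)}(\zeta)/l!=\int D_f(z-\zeta)^{-l-1}dA$. If these numbers vanish for $l<j$, then expansion of the Cauchy kernel at $\zeta$ gives
\[
F(\lambda)=\int\Big(\frac{\lambda-\zeta}{z-\zeta}\Big)^j\frac{D_f(z)}{z-\lambda}\,dA(z),
\]
which proves (iii). For (iv), let $|\lambda|\le e$, put $r=|\lambda-\zeta|$ and $t=|z-\zeta|$, and take $j=\lceil m(r)/2\rceil$. Since $y\le t$, we have $|D_f(z)|\le Cte^{-\Lambda(t)/2}$. Using $\Lambda(t)\ge\Lambda(r)-m(r)\log(t/r)$, we obtain $(r/t)^j|D_f(z)|\le C(t+r)e^{-\Lambda(r)/2}$. Now integrate.
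\end{proof}

\subsection{Continuation across the circle.}
Fix $\phi\in(\Hw)^*$. For $f\in\Hw$, the product $D_f\phi$, taken to be zero in $\cD$, is integrable and at most $Cy^{-k}$ in modulus. Its Cauchy transform
\[
R_f(\lambda)=\int\frac{D_f(z)\phi(z)}{\lambda-z}\,dA(z)
\]
is locally integrable and satisfies $\dbar R_f=D_f\phi$. Splitting the integral at a small multiple of $\dist(\lambda,\T)$ from $\lambda$, we find that
\begin{equation}\label{Rbound}
|R_f|\le C(1+|y|^{-k})\qquad\text{off }\T .
\end{equation}
The function $F\phi+R_f$ is analytic for $|z|>1$. By Proposition \ref{ext}(ii),
\begin{equation}\label{laurent}
F\phi+R_f=\sum_{j\ge0}\ip{z^jf}\phi\,z^{-j-1},\qquad|z|>e .
\end{equation}
It is thus the projection of $f\phi$ onto the negative frequencies. The next statement is a form of the Carleman--Domar continuation.

\begin{prop}\label{cont}
Let $M\ne\{0\}$ be an invariant subspace annihilated by $\phi$, and let $E$ be the closed set where $\kappa_M=\infty$. If $g$ belongs to the right-hand side of \eqref{standard}, then $G\phi+R_g$ extends from $|z|>1$ to an analytic function $\Psi$ in $\C\setminus E$, and
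\[
f\Psi=fR_g-gR_f\quad\text{in }\D,\qquad f\in M .
\]
\end{prop}

\begin{proof}
Let $f\in M$ be non-zero. By \eqref{laurent}, $F\phi+R_f=0$ for $|z|>1$. Suppose that $\ord_\zeta f=j<\infty$. Near $\zeta$, the function $1/F_j$ is continuous and has bounded $\dbar$-derivative, so the Leibniz rule applies in the sense of distributions:
\[
\dbar(R_f/F_j)=(z-\zeta)^{-j}F_j^{-2}D_f\,(F\phi+R_f)=0 .
\]
By Weyl's lemma, $-R_f/f$ in $\D$ is a meromorphic continuation of $\phi$ through $\zeta$, with a pole of order at most $j$ there. Any two non-zero elements of $M$ are simultaneously non-zero at some point of $\T$, so the continuation does not depend on $f$. We obtain a meromorphic function $\Phi$ in $\C\setminus E$, whose pole at $\zeta\in\T\setminus E$ has order at most $\kappa_M(\zeta)$.

Put $\Psi=G\Phi+R_g$. It is analytic in $\D$, because at each point of $\D$ some $f\in M$ vanishes to no higher order than $g$. Near $\zeta\in\T\setminus E$ write $G\Phi=G_j\cdot(z-\zeta)^j\Phi$ with $j=\kappa_M(\zeta)$. This shows that $\dbar(G\Phi)=-D_g\phi$, so $\Psi$ is analytic near $\zeta$ as well.
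\end{proof}

\section{A maximum principle across the circle}\label{maxsec}

In this section $E\subset\T$ is a non-empty closed set. We mostly use the coordinate $w=x+iy$ defined by $z=e^{-iw}$, and keep the same names for functions and sets. These become $2\pi$-periodic, the disk corresponds to $y<0$, and $E\subset\R$. We write $d(x)=\dist(x,E)\le\pi$. The symbol $B(x,r)$ denotes a disk in the $w$-plane, and $P[\,\cdot\,]$ is the Poisson integral in $y<0$.

Let $f\in\Hw$ be non-zero and flat on $E$. By Proposition \ref{ext}(i) we have $|D_f|\le\tau$, where $\tau=Cy^{-k}e^{-\Lambda(y)}$ for $y>0$ and $\tau=0$ for $y\le0$. The set
\[
\Omega=\{|F|>\tau\}
\]
is open, lies in $y<1$, and is disjoint from $E$. In the $z$-plane, the function $1_\Omega\,\dbar F/F$ is bounded and has compact support. Its Cauchy transform $T$ is therefore bounded and continuous, and $Fe^{-T}$ is analytic and zero-free in $\Omega$. Put $V=C-\log|Fe^{-T}|$, with $C$ so large that $V\ge1$. Then $V$ is continuous with values in $[1,\infty]$, it differs from $-\log|F|$ by a bounded function, and it has the following properties.
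\begin{itemize}
\item[(V1)] $V$ is harmonic in $\Omega$, and $V\le C\Lambda(y)$ in $\Omega\cap\{y>0\}$.
\item[(V2)] Outside $\Omega$, we have $V\ge c_1\Lambda(y)$ if $y>0$, and $V=\infty$ if $y\le0$ or $y\ge1$.
\item[(V3)] $V(w)\ge c\Lambda(\dist(w,E))$.
\end{itemize}
The last one comes from Proposition \ref{ext}(iv) and \eqref{doubling}. Note also that $V$ is integrable on $\T$ and superharmonic in $\D$, and that $P[V]\le V$ there.

We will repeatedly use the following observation.
\begin{itemize}
\item[$(\ast)$] If $S$ is continuous in a disk $O$ with values in $[0,\infty]$, superharmonic in $O\cap\Omega$, and $S\ge L$ in $O\setminus\Omega$, then $\min(S,L)$ is superharmonic in $O$.
\end{itemize}
Indeed, at the points outside $\Omega$ this function takes its largest value.

Next we attach a length scale to a continuous superharmonic function $U$ in $y<0$ with values in $[0,\infty]$. For $x\notin E$ and $d=d(x)$, let
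\[
U^*(x)=\inf\{U(w):|w-(x-3id)|\le d\}.
\]
On the half-disk $B^-=B(x,d)\cap\{y<0\}$ we have
\begin{equation}\label{harnack}
\int_{B^-}U\,dA\le Cd^2U^*(x),\qquad U\ge c\,\frac{|y|}d\,U^*(x).
\end{equation}
The first bound holds because $U$ dominates its Poisson integral taken over any horizontal line at a height between $-d$ and $0$. The second follows by comparison with the Green function of the half-plane with pole at $x-3id$.

Let $\gamma_U(x)$ be the largest $r\in(0,d]$ such that
\[
rU^*(x)/d\le\Lambda(r),
\]
and put $\gamma_U=0$ on $E$. If $\gamma_U(x)<d$, then equality holds at $r=\gamma_U(x)$, and the reverse inequality holds for all larger $r$. With $\theta=1/(1+\alpha)<1$, we have for $s\ge1$
\begin{equation}\label{sublinear}
U_1^*(x)\le sU_2^*(x)\quad\Longrightarrow\quad\Lambda(\gamma_{U_1}(x))\le s^\theta\Lambda(\gamma_{U_2}(x)).
\end{equation}
To see this, denote the two scales by $\gamma_1$ and $\gamma_2$. We may assume that $\gamma_1<\gamma_2$. Then $\Lambda(\gamma_1)/\gamma_1\le s\Lambda(\gamma_2)/\gamma_2$, while $\gamma_2/\gamma_1\ge(\Lambda(\gamma_1)/\Lambda(\gamma_2))^\alpha$ by \eqref{doubling}.

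\begin{prop}\label{lower}
There is $c_2>0$ such that $V\ge c_2\Lambda(r)$ in $\overline{B(x,r)}$ whenever $x\in\R$, $r>0$ and $r\ge\gamma_V(x)$.
\end{prop}

\begin{proof}
If $r\ge d=d(x)$, this follows from (V3) and \eqref{doubling}. Otherwise $rV^*(x)/d\ge\Lambda(r)$, so \eqref{harnack} gives $V\ge c\Lambda(r)$ in $B(x-ir/2,r/4)$. By (V2) and $(\ast)$, the function $\min(V,c_1\Lambda(2r))$ is positive and superharmonic in $B(x,2r)$. Comparison with the Green function of this disk finishes the proof.
\end{proof}

The same bound holds for every function which dominates $V$ outside $\Omega$ and is superharmonic inside. This will allow us to remove constant factors from our estimates.

\begin{prop}\label{lowerS}
There is $c_3>0$ with the following property. If $S$ is continuous with values in $[0,\infty]$, superharmonic in $\Omega$, and $S\ge V$ outside $\Omega$, then $S\ge c_3\Lambda(r)$ in $\overline{B(x,r)}$ whenever $r>0$ and $r\ge\gamma_V(x)$.
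\end{prop}

\begin{proof}
Put $L=c_2\Lambda(r)$. By (V1) and \eqref{doubling}, there is $K\ge2$ such that $V\le L/4$ in $\Omega\cap\{y\ge Kr/2\}$. Let $O=B(x,K^2r)$. By (V2) and \eqref{doubling}, there is $A>0$ such that $AS\ge L$ in $O\setminus\Omega$. Both $K$ and $A$ are independent of $x$, $r$ and $S$.

By $(\ast)$, the function $\min(V+AS,L)$ is superharmonic in $O$, and by Proposition \ref{lower} it equals $L$ in $\overline{B(x,r)}$. Comparison with $\log(K^2r/|w-x|)$ shows that $V+AS\ge L/2$ on the circle $|w-x|=Kr$. On the third of this circle where $y\ge Kr/2$ we then have $AS\ge L/4$, both inside and outside $\Omega$. The function $\min(AS,L)$ is also superharmonic in $O$, so it dominates its Poisson integral in $B(x,Kr)$. Hence $AS\ge L/36$ in $\overline{B(x,r)}$.
\end{proof}

We turn to upper bounds for analytic functions. Here we need the following well-known fact (compare \cite{fs}): if $0<p<1$ and $u\ge0$ is continuous and subharmonic, then the value of $u^p$ at the center of a disk is at most $C_p$ times its area mean. To prove it for the unit disk, take a point $z_0$ at which $(1-|z|)^{2/p}u$ is largest. On the disk of radius $(1-|z_0|)/2$ about $z_0$ we have $u\le C_pu(z_0)^{1-p}u^p$, and the mean value inequality there gives the claim.

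\begin{prop}\label{upper}
Let $\Psi$ be analytic off $E$ and let $U$ be as above. Suppose that
\[
\log|\Psi|\le C\big(1+\Lambda(|y|)+U1_{\{y<0\}}\big),\qquad y\ne0 .
\]
Then $\log|\Psi(x+iy)|\le C\Lambda(\gamma_U(x))$ for $x\notin E$ and $|y|\le\gamma_U(x)/20$.
\end{prop}

\begin{proof}
Write $d=d(x)$ and $p=\alpha/2$. By \eqref{doubling}, \eqref{harnack} and H\"older's inequality, the mean of $(\log^+|\Psi|)^p$ over $B(x,d)$ is at most $C(\Lambda(d)+U^*(x))^p$. Hence
\[
\log|\Psi|\le C(\Lambda(d)+U^*(x))\qquad\text{in }B(x,d/2).
\]
Put $\eta=\gamma_U(x)/20$, and consider the lower half of the disk $B(x+2i\eta,d/3)$. It is contained in $B(x,d/2)$, and on its diameter $\log|\Psi|\le C\Lambda(\eta)$. Seen from $x+iy$ with $|y|\le\eta$, its semicircle has harmonic measure at most $C\eta/d$. Thus
\[
\log|\Psi(x+iy)|\le C\Lambda(\eta)+C\frac\eta d\big(\Lambda(d)+U^*(x)\big)\le C\Lambda(\gamma_U(x)),
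\]
by the definition of $\gamma_U$.
\end{proof}

\begin{prop}\label{smirnov}
Let $f\in\Hw$ be non-zero and flat on $E$, and let $\Theta$ be an inner divisor of $f$. Suppose that $\Psi$ is analytic off $E$, that $\log|\Psi|\le C(1+\Lambda(y))$ for $y>0$, and that $\log|f\Psi/\Theta|\le C(1+\Lambda(|y|))$ for $y<0$. Then $f\Psi/\Theta\in N^+$.
\end{prop}

\begin{proof}
Since $|f|\le|f/\Theta|\le C$ in $\D$, Proposition \ref{upper} applies with $U=V$. Let $y<0$ and $r=\max(\gamma_V(x),|y|)$. Using that proposition if $|y|\le\gamma_V(x)/20$, and the hypothesis otherwise, we get
\[
\log|(f\Psi/\Theta)(x+iy)|\le C(1+\Lambda(r)).
\]
By Proposition \ref{lower}, $V\ge c_2\Lambda(r)$ on $[x-r,x+r]$, so the right-hand side is at most $CP[V](x+iy)$. As $V$ is integrable on $\T$, the claim follows.
\end{proof}

We can now prove the main estimate of the paper.

\begin{prop}\label{maxprin}
Let $g\in\Hw$ be non-zero and flat on $E$. Let $\Psi$ be analytic in $\C\setminus E$, of class $N^+$ in $\D$, and bounded for $|z|\ge e$. Suppose that
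\begin{equation}\label{hyp}
|\Psi|\le Cy^{-k}\big(1+|G|e^{\Lambda(y)}\big),\qquad0<y<1 .
\end{equation}
Then $|\Psi(z)|\le C\dist(z,E)^{-k}$ for $|z|\le e$, with new constants $C$ and $k$.
\end{prop}

\begin{proof}
Let $\Omega$ and $V$ be the set and the function associated with $g$.

\emph{Step 1: a bound with a constant factor in the exponent.} Put $v=\log^+|\Psi|$ on $\R\setminus E$. Then $v$ is integrable over a period, and $\log^+|\Psi|\le P[v]$ for $y<0$. Let $h=v/V$, and let $\mathcal M$ be the centered maximal operator with respect to the measure $V\,dx$. The Poisson kernel is an average of indicator functions of centered intervals. Together with Harnack's inequality, this gives
\[
P[v]^*(x)\le P[hV](x-3id)\le\mathcal Mh(x)\,P[V](x-3id)\le C\,\mathcal Mh(x)\,V^*(x),
\]
where $d=d(x)$. By Proposition \ref{upper}, \eqref{sublinear} and Proposition \ref{lower},
\[
v\le C\Lambda(\gamma_{P[v]})\le C(1+\mathcal Mh)^\theta\Lambda(\gamma_V)\le C(1+\mathcal Mh)^\theta\,V .
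\]
That is, $h\le C(1+\mathcal Mh)^\theta$ almost everywhere.

Take $L^p$-norms over a period, with respect to $V\,dx$ normalized to have mass one. For any measure on the line, $\mathcal M$ is of weak type $(1,1)$, and so it is bounded on $L^p$ uniformly for $p\ge p_0>1$. Since $h\in L^1$, we have $\mathcal Mh\in L^p$ for all $p<1$. Hence $h\in L^{p_0}$ with $p_0=\theta^{-1/2}$. For $p_j=p_0\theta^{-j}$ we obtain
\[
\|h\|_{p_{j+1}}\le C(1+\|h\|_{p_j})^\theta,
\]
with $C$ independent of $j$. Because $\theta<1$, these norms stay bounded, and $h\in L^\infty$.

It follows that $\log|\Psi|\le CP[V]\le CV$ for $y<0$. We may now apply Proposition \ref{upper} with $U=V$. Combined with \eqref{hyp}, it yields at all points off $E$ with $0\le y<1$
\begin{equation}\label{crude}
\log|\Psi(x+iy)|\le C_0\Lambda(r),\qquad r=\max(\gamma_V(x),y).
\end{equation}
By Proposition \ref{lower}, we conclude that $\log|\Psi|\le CV$ in all of $\Omega$.

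\emph{Step 2: removal of the factor.} At points outside $\Omega$ with $0<y<1$, we have $|\Psi|\le Cy^{-k}$ by \eqref{hyp}, and $V\ge cy^{-\alpha}$ by (V2). At all other points outside $\Omega$, $V$ is infinite. We can therefore fix $k_1,C_1>0$ such that
\[
u=\big(\log|\Psi|-k_1\log V-C_1\big)^+
\]
vanishes outside $\Omega\cup E$. The function $\log V$ is superharmonic in $\Omega$, so $u$ is continuous and subharmonic off $E$. Put $u=0$ on $E$. By Step 1, the number $t=\sup_\Omega u/V$ is finite. We claim that $t=0$.

Suppose that $t>0$. For $\varepsilon>0$, consider
\[
S=\big((t+\varepsilon)V-u\big)/t .
\]
Since $S\ge\varepsilon V/t$, this function is non-negative, and it is continuous also at the points of $E$, where it is infinite. It is superharmonic in $\Omega$, and $S\ge V$ outside $\Omega$. Proposition \ref{lowerS} and \eqref{crude} give $S\ge c_3u/C_0$ in $\Omega\cap\{y\ge0\}$. Letting $\varepsilon\to0$, we get
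\[
u\le t'V\quad\text{for }y\ge0,\qquad\text{where }t'=(1/t+c_3/C_0)^{-1}<t .
\]
In the disk we have $u\le P[v]$, so the restrictions of $u$ to concentric circles are uniformly integrable. They converge to $u$ on $\T\setminus E$. Hence $u\le P[u]\le t'P[V]\le t'V$ in the disk too. This contradicts the choice of $t$.

\emph{Step 3: conclusion.} We have shown that $|\Psi|\le CV^{k_1}$ off $E$. By (V1), the bound $|\Psi|\le Cy^{-k}$ thus holds in the whole annulus $0<y<1$, and not only outside $\Omega$. In $\D$, the function $V$ is integrable with respect to area. So for a small $p>0$, the function $|\Psi|^p$ is integrable over $|z|<e^2$. It is subharmonic off $E$, and the mean value inequality gives $|\Psi(z)|^p\le C\dist(z,E)^{-2}$ for $|z|\le e$.
\end{proof}

\section{An approximate identity for flat functions}\label{apprsec}

Let $g\in\Hw$ be non-zero and flat on a non-empty closed set $E\subset\T$. Multiplying $g$ by a bounded analytic function will in general take it out of $\Hw$. We show that this does not happen if the multiplier is analytic and bounded on a larger domain, whose boundary meets $\T$ only in $E$. The reason is a Hardy-type inequality in narrow cones over $E$.

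\begin{prop}\label{hardy}
For a sufficiently small $\delta\in(0,1/2)$, the function $|G|^2y^{-2}\rho^{-1}$ is integrable over the part of the $z$-plane where $0<y\le1/2$ and $d(x)\le\delta y$.
\end{prop}

\begin{proof}
We work in the $w$-plane. There $G$ is bounded and $|\dbar G|=\rho^{1/2}q$, where $q$ is periodic, vanishes outside $0<y<1$, and is square integrable over a period. It suffices to consider $y$ so small that $m=m(y)\ge3$. Let $d(x)\le\delta y$ and $j=\lceil m\rceil$. Apply the Cauchy--Green formula to the function $G(\xi)(\xi-x)^{-j}$ in the region $|\xi-x|>\delta y$, and substitute $\xi=x+y\sigma$ with $\sigma=\sigma_1+i\sigma_2$. We get
\begin{equation}\label{cg}
|G(x+iy)|\le\delta^{-j}\sup_{|\sigma|=\delta}|G(x+y\sigma)|+y\int_{\sigma_2>0}\frac{|\dbar G(x+y\sigma)|}{|\sigma|^j\,|\sigma-i|}\,dA(\sigma).
\end{equation}

The points in the supremum lie within $2\delta y$ of $E$. By Proposition \ref{ext}(iv) and \eqref{doubling}, the first term is at most
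\[
C\exp\big(C\Lambda(y)\log(1/\delta)-c\,\delta^{-\alpha}\Lambda(y)\big),
\]
with constants independent of $\delta$. Fix $\delta$ so small that this is at most $Ce^{-2\Lambda(y)}$. After division by $y\rho^{1/2}$, the first term is then bounded.

For the second term, put
\[
\varphi(\sigma)=\frac{\sigma_2^{-\alpha}-1}{\alpha}+\log|\sigma| .
\]
Since $|\sigma|\ge\sigma_2$, we have $\varphi\ge0$. By \eqref{tangent} and \eqref{doubling},
\[
\Big(\frac{\rho(y\sigma_2)}{\rho(y)}\Big)^{1/2}|\sigma|^{-j}\le C(1+\sigma_2^{-k})e^{-m\varphi(\sigma)}\le C(1+\sigma_2^{-k})e^{-3\varphi(\sigma)} .
\]
After division by $y\rho^{1/2}$, the second term in \eqref{cg} is therefore at most
\[
C\int_{\sigma_2>0}J(\sigma)\,q(x+y\sigma)\,dA(\sigma),\qquad J(\sigma)=\frac{(1+\sigma_2^{-k})\exp(-3\sigma_2^{-\alpha}/\alpha)}{|\sigma|^3\,|\sigma-i|}.
\]
For fixed $\sigma$, the $L^2$-norm of $q(x+y\sigma)$ over $0<x<2\pi$, $y>0$ equals $\sigma_2^{-1/2}$ times that of $q$. As $\int J(\sigma)\sigma_2^{-1/2}dA(\sigma)<\infty$, Minkowski's inequality completes the proof.
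\end{proof}

With this $\delta$, put $\ell(x)=\min(d(x)/\delta,1/4)$. Define $\chi=1$ where $y\le\ell(x)$, $\chi=2-y/\ell(x)$ where $\ell(x)<y<2\ell(x)$, and $\chi=0$ elsewhere. This function is locally Lipschitz off $E$, and $|\nabla\chi|\le C/y$. At almost every point where its gradient is non-zero, either $d(x)\le\delta y$ or $1/4\le y\le1/2$. From now on we work in the $z$-plane. The function
\[
\widetilde D=\chi D_g-G\,\dbar\chi
\]
equals $-\dbar(\chi G)$ off $E$ and vanishes in $\D$. By Propositions \ref{ext} and \ref{hardy},
\begin{equation}\label{energy}
\int|\widetilde D|^2\rho^{-1}dA<\infty .
\end{equation}
Let $W$ be the bounded Lipschitz domain which contains the origin and is given by $y<3\ell(x)$. The support of $\chi$ lies in $W\cup E$.

We will use two facts about harmonic measure in $W$. By Dahlberg's theorem \cite{dahlberg}, on a bounded Lipschitz domain it has a square integrable density with respect to arc length. By Beurling's projection theorem (see \cite{gm}), if $z\in W$, $\zeta\in\partial W$ and $t=|z-\zeta|$, then the part of $\partial W$ within distance $2t$ of $\zeta$ has harmonic measure at least $c$ at $z$.

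For $\varepsilon>0$ we also fix a function $\psi_\varepsilon$ with values in $[0,1]$ and Lipschitz constant $1/\varepsilon$, equal to $0$ where $\dist(z,E)\le\varepsilon$ and to $1$ where $\dist(z,E)\ge2\varepsilon$.

\begin{prop}\label{identity}
There are analytic functions $H_n$ in $W$ with the following properties.
\begin{enumerate}[(i)]
\item $|H_n|\le1$, and $H_n\to1$ pointwise in $W$.
\item $|H_n(z)|\le C_{n,j}\dist(z,E)^j$ for every $j\ge1$.
\item $H_ng\in\Hw$, and $H_ng\to g$ in norm.
\item $\ip{H_ng}\phi=\int H_n\widetilde D\phi\,dA$ for every $\phi\in(\Hw)^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\log|g|$ is integrable on $\T$, Proposition \ref{ext}(iv) shows that $\Lambda(d(x))$ is integrable over a period, and so is $d(x)^{-\alpha}$. On $\partial W$ we have $\dist(z,E)\ge c\,d(x)$. By Dahlberg's theorem and the Cauchy--Schwarz inequality, $\dist(z,E)^{-\alpha/2}$ is integrable with respect to harmonic measure.

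As in \cite{lm}, we truncate. Let $u_n$ be the harmonic extension to $W$ of the function equal to $\dist(z,E)^{-\alpha/2}$ where $\dist(z,E)<1/n$, and to $0$ on the rest of $\partial W$. Let $H_n$ be the analytic function with $|H_n|=e^{-u_n}$ and $H_n(0)>0$. By dominated convergence $u_n\to0$ locally uniformly, which gives (i). By Beurling's theorem, $u_n(z)\ge c\dist(z,E)^{-\alpha/2}$ when $\dist(z,E)<1/(3n)$. This gives (ii).

Let $H$ be one of the functions $H_n$ or $H_n-1$. Apply the Cauchy--Green formula to $\psi_\varepsilon\chi HG$, which is continuous and has compact support in $W$. By Proposition \ref{ext}(iv), $G\,\dbar\psi_\varepsilon\to0$ uniformly as $\varepsilon\to0$. In the limit we get
\[
H(\lambda)g(\lambda)=\int\frac{H(z)\widetilde D(z)}{z-\lambda}\,dA(z),\qquad\lambda\in\D .
\]
The Taylor coefficients of $Hg$ are thus the numbers $\int H\widetilde Dz^{-j-1}dA$. Bessel's inequality in $L^2(\rho\,dA)$ and Proposition \ref{moments} give
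\[
\|Hg\|^2\le C\int|H|^2|\widetilde D|^2\rho^{-1}dA .
\]
Now (iii) follows from \eqref{energy} and dominated convergence. Finally, (iv) holds for $\phi=z^{-j-1}$, and both sides are continuous in $\phi$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{The description of invariant subspaces.}
It remains to combine the maximum principle with the approximate identity.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly $M$ is contained in the right-hand side of \eqref{standard}. Let $g$ be a non-zero element of the latter, and let $\phi\in(\Hw)^*$ annihilate $M$. We must show that $\ip g\phi=0$. Let $E$ and $\Psi$ be as in Proposition \ref{cont}. If $E$ is empty, then $\Psi$ is entire and vanishes at infinity, and the claim follows from \eqref{laurent}. Assume that $E$ is non-empty.

By Proposition \ref{moments} and \eqref{Rbound}, the function $\Psi$ satisfies \eqref{hyp} and is bounded for $|z|\ge e$. Write $\Theta=\Theta_M$. Every non-zero $f\in M$ is flat on $E$, and in $\D$ we have
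\[
f\Psi/\Theta=(f/\Theta)R_g-(g/\Theta)R_f .
\]
By \eqref{Rbound} and Proposition \ref{smirnov}, this function lies in $N^+$. Hence $\Psi$ is of bounded characteristic in $\D$, and the singular inner function in the denominator of its canonical factorization divides $f/\Theta$ for all $f\in M$. By the definition of $\Theta$, this denominator is constant. So $\Psi\in N^+$, and Proposition \ref{maxprin} gives
\begin{equation}\label{poly}
|\Psi(z)|\le C\dist(z,E)^{-k},\qquad|z|\le e .
\end{equation}

Fix $n$. The function $\Gamma=\psi_\varepsilon\chi H_n$ is Lipschitz and has compact support in $\C\setminus E$. Since $\dbar\Psi=0$ there and $\dbar R_g=D_g\phi$, we have
\[
\int(\Psi-R_g)\,\dbar\Gamma\,dA=\int\Gamma D_g\phi\,dA .
\]
Here $\dbar\Gamma=\psi_\varepsilon H_n\dbar\chi+\chi H_n\dbar\psi_\varepsilon$. The contribution of the second term tends to zero with $\varepsilon$, by \eqref{poly}, the local integrability of $R_g$, and Proposition \ref{identity}(ii). The first term vanishes in $\D$, and outside the disk $\Psi-R_g=G\phi$. The function $G\phi\,\dbar\chi$ is integrable by Proposition \ref{hardy} and the Cauchy--Schwarz inequality. Letting $\varepsilon\to0$, we obtain
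\[
\int H_nG\phi\,\dbar\chi\,dA=\int H_n\chi D_g\phi\,dA .
\]
By Proposition \ref{identity}(iv), this says that $\ip{H_ng}\phi=0$. Since $H_ng\to g$ in $\Hw$, we conclude that $\ip g\phi=0$.
\end{proof}

\subsection{Generators and the backward shift.}
The two corollaries follow by soft arguments.

\begin{proof}[Proof of Corollary \ref{cyclic}]
Let $M\ne\{0\}$. We first find $f\in M$ with $\ord_\zeta f=\kappa_M(\zeta)$ for all $\zeta\in\T$. If $j=\kappa_M(\zeta_0)$ is finite, choose $f_0\in M$ of order $j$ at $\zeta_0$, and a closed arc $I$ centered at $\zeta_0$ on which $f_0/(z-\zeta_0)^j$ has no zeros. The map $f\mapsto f/f_0$ is continuous from $M$ to $C^1(I)$, and the range of a function in $C^1(I)$ has area zero. Adding small multiples of $f_0$, we see that the functions $f$ for which $f/f_0$ has no zeros on $I$ form an open dense subset of $M$. They have the required orders on $I$. Countably many such arcs cover the set where $\kappa_M$ is finite, so Baire's theorem provides $f$.

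Write the inner factor of $f$ as $\Theta_M\Theta_1$. Then $f_1=f/\Theta_1$ is the image of $f$ under the Toeplitz operator with symbol $\overline{\Theta_1}$. This operator is a contraction on $H^2$ and commutes with the backward shift, so it does not increase any of the tails $\sum_{n\ge j}|a_n|^2$. Since $\omega$ is increasing, summation by parts gives $f_1\in\Hw$. As $|f_1|=|f|$ on $\T$, the two functions have the same orders of vanishing there. By Theorem \ref{main}, $f_1$ generates $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{backward}]
The annihilator $M$ of $N$ under the Cauchy pairing is a non-zero invariant subspace of $\Hw$. A function $f\in\Hw$ annihilates $K_\Theta$ if and only if $\Theta$ divides $f$, and its pairing with $z^j(1-\overline\zeta z)^{-j-1}$ equals $f^{(j)}(\zeta)/j!$. By Theorem \ref{main}, the span in the statement, with $\Theta=\Theta_M$ and $\kappa=\kappa_M$, also has annihilator $M$. Its closure is therefore $N$.
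\end{proof}

\subsection{The counterexample.}
We will exhibit a function $g$ which is flat at the point $1$, but does not belong to the invariant subspace generated by $(1-z)g$. The two functions have the same inner factor and the same orders of vanishing on $\T$, so this subspace is not standard.

\begin{proof}[Proof of Theorem \ref{example}]
The numbers $|\sin(\pi n^{1/4})|$ change by $O(n^{-3/4})$ when $n$ increases by one. Hence $v_{n+1}/v_n\to1$, and the shift is bounded. With $t=s^4$, consider the entire function
\[
Q(t)=\frac{\sin(\pi s)\sinh(\pi s)}{s^2}=\pi^2\prod_{j\ge1}\Big(1-\frac t{j^4}\Big).
\]
We have $|Q'(j^4)|\asymp j^{-5}e^{\pi j}$ and $v_{j^4}=j^{-23/4}e^{\pi j}$. As $\sum j^{-3/2}<\infty$, the function
\[
g(z)=\sum_{j\ge1}\frac{z^{j^4}}{Q'(j^4)}
\]
belongs to our space. The function $b(t)=Q(t)/(t-1)$ is entire, and $|b(n)|/v_n\le Cn^{-9/16}$. Therefore $\phi(\sum a_nz^n)=\sum a_n b(n)$ is a bounded linear functional.

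Let $\Gamma_l$ be the circle $|t|=(l+1/2)^4$, and choose the root $s$ with $|\arg s|\le\pi/4$. On $\Gamma_l$ we have $|Q(t)|\ge c|s|^{-2}e^{2|s|}$. The residue theorem gives $\sum_jp(j^4)/Q'(j^4)=0$ for every polynomial $p$. This means that $g$ is flat at $1$.

Now fix an integer $n\ge0$. Within a bounded distance of $\Gamma_l$ we have, as $l\to\infty$,
\[
\frac{Q'(t)}{Q(t)}=\frac{\pi\cot(\pi s)+\pi\coth(\pi s)-2/s}{4s^3}=O(l^{-3}).
\]
So $Q(t+n)/Q(t)\to1$ uniformly on $\Gamma_l$, and
\[
\phi(z^ng)=\sum_{j\ge1}\frac{b(j^4+n)}{Q'(j^4)}=\lim_{l\to\infty}\frac1{2\pi i}\int_{\Gamma_l}\frac{Q(t+n)}{Q(t)}\,\frac{dt}{t+n-1}=1 .
\]
Thus $\phi$ vanishes on $z^n(1-z)g$ for all $n\ge0$, while $\phi(g)=1$.
\end{proof}

\end{document}
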